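\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Sharp rates and uniqueness in the supercooled Stefan problem]{Time-stepping for the supercooled Stefan problem with arbitrary initial data: sharp global rates and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kaushansky, Reisinger, Shkolnikov and Song showed that the explicit Euler scheme for the supercooled Stefan problem converges, through blow-ups, to the physical solution when the initial density is bounded and piecewise monotone. We prove convergence for every initial law, with explicit global error bounds. The order is $\frac12$ in $L^1$ and $\frac13$ in the L\'evy distance, and neither exponent can be improved. Since the bounds apply to any physical solution, physical solutions are always unique. The order in the L\'evy distance rises to $\frac12$ away from time zero, and on the whole half-line under the assumption of the above authors. We also prove their conjecture on the local rate of uniform convergence.
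\end{abstract}

\maketitle

\section{Introduction}

The freezing of a supercooled liquid on a half-line is modelled by the free boundary problem
\begin{equation}\label{eq:Stefan}
\begin{split}
&\partial_t u=\tfrac12\partial_{xx}u,\quad x>\La_t,\;\;t>0,\\
&u(0,x)=\alpha f(x),\quad u(t,\La_t)=0,\quad \dot\La_t=\tfrac12\partial_xu(t,\La_t),\quad \La_0=0.
\end{split}
\end{equation}
Here $-u$ is the temperature in units of the latent heat, $\La$ is the freezing front, $f$ is a probability density and $\alpha>0$. It has been known since the work of \textsc{Sherman} \cite{Sher} that the speed of the front may become infinite in finite time.

\medskip

A probabilistic formulation, developed in \cite{DIRT,NS,HLS,DNS}, makes sense past such times. Let $X_{0-}\ge0$ be a random variable, whose law takes the place of $f$, and let $B$ be an independent standard Brownian motion. One seeks a non-decreasing right-continuous $\La$, with $\La_{0-}=0$, such that
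\begin{equation}\label{eq:MV}
X_t=X_{0-}+B_t-\La_t,\qquad \tau=\inf\{t\ge0:X_t\le0\},\qquad \La_t=\alpha\pp(\tau\le t).
\end{equation}
A solution is called \emph{physical} if its jumps are as small as possible, that is,
\begin{equation}\label{eq:phys}
\La_t-\La_{t-}=\inf\big\{x>0:\ \alpha\pp\big(\tau\ge t,\,X_{t-}\in[0,x]\big)<x\big\},\quad t\ge0.
\end{equation}
In particular, $\La_0$ is an explicit function of the initial law. Physical solutions exist: the minimal solution of \eqref{eq:MV} is one, see \cite[Theorem 6.5]{CRS} for integrable $X_{0-}$ and \cite[Theorems 4.1, 4.7]{LS2} in general.

\medskip

Uniqueness has so far required additional hypotheses. \textsc{Delarue, Nadtochiy and Shkolnikov} \cite{DNS} proved it under the condition
\begin{equation}\tag{A}\label{ass}
\text{$X_{0-}$ has a bounded density with finitely many changes of monotonicity on compacts.}
\end{equation}
Other classes of data are treated in \cite{LS,MS}, and \textsc{Munoz} \cite{Mun} showed that short-time uniqueness implies global uniqueness. Recently, \textsc{Blore and Hambly} \cite[Theorem 3.1]{BH} obtained uniqueness for bounded densities, provided that the jumps of the minimal solution do not accumulate at time zero. To our knowledge, the general case has remained open.

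\medskip

We study the following scheme from \cite{KR,KRSS}.

\begin{dfn}
For $\De>0$, let $\La^\De_0=\La_0$ and
\[
\La^\De_{n\De}=\alpha\pp\Big(\min_{0\le m\le n-1}\big(X_{0-}+B_{m\De}-\La^\De_{m\De}\big)<0\Big),\quad n=1,2,\ldots,
\]
and put $\La^\De_t=\La^\De_{\lfloor t/\De\rfloor\De}$ for $t\ge0$.
\end{dfn}

The main theorem of \textsc{Kaushansky, Reisinger, Shkolnikov and Song} \cite[Theorem 1.3]{KRSS} states that $\La^\De\to\La$ in the Skorokhod M1 topology under \eqref{ass}. It comes with no rate, apart from a bound on an initial interval free of jumps \cite[Theorem 1.5]{KRSS}. \textsc{Cuchiero, Reisinger and Rigger} \cite{CRR} then proved, for general data and along nested grids, that an implicit variant converges to the minimal solution, and noted that the same holds for the explicit scheme. Their rate, which concerns a Donsker-type scheme, is obtained under assumptions that exclude blow-ups.

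\medskip

Our main result is a global error bound with no hypothesis on the initial law. One always has $\La^\De\le\La$, so the L\'evy distance between the two functions is
\[
\rho(\De):=\inf\big\{\lambda>0:\ \La_t\le\La^\De_{t+\lambda}+\lambda\ \text{ for all }t\ge0\big\}.
\]
It measures the distance between the completed graphs, and thus quantifies M1 convergence.

\begin{thm}\label{thm:main}
Let $X_{0-}\ge0$ be arbitrary, let $\La$ be any physical solution, let $\De>0$, and set $\eta:=30\alpha\sqrt\De$. Then $\La^\De\le\La$ and
\begin{align}
\int_0^T(\La_t-\La^\De_t)\dd t&\le\eta\,(\alpha+\sqrt T),&&T>0,\label{eq:L1}\\
\La_t&\le\La^\De_{t+h+\De}+\frac{\eta}{\sqrt h},&&t\ge0,\;\;h\ge\eta.\label{eq:delay}
\end{align}
In particular, $\rho(\De)\le\De+\max(\eta,\eta^{2/3})$, and $\La^\De|_{[0,T]}\to\La|_{[0,T]}$ in the M1 topology for every continuity point $T>0$ of $\La$. Moreover, the physical solution is unique.
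\end{thm}

\begin{rmk}
Physical and minimal solutions therefore coincide. Results that assume uniqueness of the physical solution, such as the continuous dependence on the initial law in \cite{Bak}, no longer need that assumption.
\end{rmk}

The proof does not locate the jumps and uses no regularity theory. We place a heat source on the graph of $\La$ and an equal sink on the numerical front, and show that extra heat of total amount $O(\sqrt\De)$ keeps the resulting potential non-negative. This is possible only if the two curves are close. The jumps of $\La$ enter with a favourable sign, as in the Laplace transform argument of \cite{BH}. The jumps of the lower curve have the unfavourable sign, which is why that argument needs an interval of continuity. The new point is that they act only where the relevant difference is non-positive, so that they do not affect its positive part.

\medskip

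Only the behaviour near time zero can push the order in the L\'evy distance below $\frac12$. Whenever $X_0=X_{0-}-\La_0$ has a density on $(0,\infty)$, we denote $\alpha$ times this density by $g$.

\begin{thm}\label{thm:half}
\begin{enumerate}[(a)]
\item For each $T_0>0$ there is a $C=C(\alpha,T_0)<\infty$ such that, for every initial law and every $\De>0$,
\[
\La_t\le\La^\De_{t+C\sqrt\De}+C\sqrt\De,\quad t\ge T_0.
\]
\item Suppose that $g$ exists and is bounded, and that $\limsup_{x\downarrow0}g(x)<1$ or $\liminf_{x\downarrow0}g(x)>0$. Then $\rho(\De)=O(\sqrt\De)$. This applies under \eqref{ass}, since $g(0+)$ then exists.
\end{enumerate}
\end{thm}

We also determine the local rate of uniform convergence.

\begin{thm}\label{thm:loc}
Suppose that $g\le A$ for some $A\ge1$, and that $g\le1-\psi$ on $(0,\delta]$ for a non-decreasing $\psi:(0,\delta]\to(0,1]$. Let $\Psi(x)=\int_0^x\psi(y)\dd y$. Then there is an $\epsilon>0$ such that, for all small $\De$,
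\begin{equation}\label{eq:loc}
\sup_{t\le\epsilon}\,(\La_t-\La^\De_t)\le\Psi^{-1}\big(14A\sqrt\De\big).
\end{equation}
If $g=1-\psi$ on $(0,\delta]$ and $\psi(0+)=0$, the left-hand side is at least $\frac14\Psi^{-1}(\sqrt\De/50)$ for all small $\De$.
\end{thm}

\begin{rmk}
This proves the conjecture in \cite[Remark 1.7(b)]{KRSS}. For $g(x)=1-cx^a$ near zero, the error has exact order $\De^{1/(2(a+1))}$, as the simulations there suggested, whereas the bound proved there is logarithmic. For $\psi(0+)>0$, \eqref{eq:loc} removes the factor $\sqrt{\log(1/\De)}$ from \cite[Theorem 1.5]{KRSS}.
\end{rmk}

The global rates are sharp as well.

\begin{prop}\label{prop:sharp}
\begin{enumerate}[(a)]
\item For every initial law with $\La_0<\alpha$ and all $0<T_0<T$, there is a $c>0$ such that $\La-\La^\De\ge c\sqrt\De$ on $[T_0,T]$ and $\rho(\De)\ge c\sqrt\De$ for all small $\De$.
\item For every function $\omega$ with $\omega(0+)=0$, there are a bounded, compactly supported initial density and a sequence $\De_j\downarrow0$ such that $\rho(\De_j)\ge\omega(\De_j)\De_j^{1/3}$ for all $j$.
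\end{enumerate}
\end{prop}

Section \ref{sec:prelim} contains the notation, a Duhamel inequality for physical solutions, and a bound on the effect of monitoring a barrier in discrete time. Theorem \ref{thm:loc} is proved in Section \ref{sec:loc}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, which relies only on Subsections \ref{sub:not} and \ref{sub:duh}. Section \ref{sec:half} deduces Theorem \ref{thm:half}, and Section \ref{sec:sharp} establishes Proposition \ref{prop:sharp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and first comparisons}\label{sub:not}

Fix a physical solution $\La$. We write $\qq=\alpha\pp$, $\qq[\xi;E]=\alpha\E[\xi\one_E]$ and $Y_t=X_{0-}+B_t$. The density of $B_t$ is $p_t$, convolution with $p_t$ is $P_t$, and $\Phi$ is the standard Gaussian distribution function.

On $\{\tau<\infty\}$ we have $\La_{\tau-}\le Y_\tau\le\La_\tau$. Hence $\La_t-\La_{t-}\le\qq(\La_{t-}\le Y_t\le\La_t)$, and
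\begin{equation}\label{eq:nojump}
\text{$\La$ does not jump at $t>0$ if the $\qq$-density of $Y_t$ is less than $1$ on $[0,\La_t]$.}
\end{equation}
Condition \eqref{eq:phys} gives
\begin{equation}\label{eq:dom}
\qq(\tau=t,\,Y_t\le\La_{t-}+x)\ge x,\quad 0<x<\La_t-\La_{t-}.
\end{equation}

For the scheme, put $t_n=n\De$, $\ell_n=\La^\De_{t_n}$ and
\[
\sigma=\inf\{t_n:Y_{t_n}<\ell_n\},\qquad k_t=\qq(\sigma\le t)=\La^\De_{t+\De}.
\]
By \eqref{eq:dom} at $t=0$, we have $\qq(Y_0<\La_0)=\La_0=\qq(Y_0\le\La_0)$. Thus $\{\sigma=0\}=\{\tau=0\}$ almost surely, $\ell_1=\ell_0$, and $(\ell_n)$ is non-decreasing. If $\ell_m\le\La_{t_m}$ for all $m\le n$, then $\{\sigma\le t_n\}\subset\{\tau\le t_n\}$ and so $\ell_{n+1}\le\La_{t_n}$. By induction,
\begin{equation}\label{eq:order}
\tau\le\sigma,\qquad \La^\De_t\le k_t\le\La_t\le\alpha,\qquad \La_t-k_t=\qq(\tau\le t<\sigma).
\end{equation}

\subsection{A Duhamel inequality}\label{sub:duh}

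Define
\[
Z(t,x)=(x-\La_t)^+-\qq(\tau>t,\,Y_t\le x),\quad t\ge0,\;\;x\in\rr,
\]
and note that $Z(t,x)=0$ for $x\le\La_t$. The next lemma is a pointwise counterpart of the Laplace transform formula in \cite[Proposition 1.1]{BH}. For continuous $\La$, it is also related to the integral equation for Root's barrier in \cite{GMO}.

\begin{lem}\label{lem:duh}
For $0\le s<t$ and $x\in\rr$,
\[
Z(t,x)\ge P_{t-s}Z(s,\cdot)(x)-\frac12\int_s^tp_{t-r}(x-\La_r)\dd r,
\]
with equality if $\La$ has no jumps in $(s,t]$.
\end{lem}

\noindent\textbf{Proof.} Let $G(r,y)=\E(x-y-B_{t-r})^+$ and $\Theta(r,y)=\pp(y+B_{t-r}\le x)$. For $r<t$ we have $\partial_yG=-\Theta$ and $\partial_rG=-\frac12p_{t-r}(x-y)$. By the strong Markov property,
\[
\begin{split}
Z(t,x)-P_{t-s}Z(s,\cdot)(x)&=G(t,\La_t)-G(s,\La_s)+\qq(s<\tau\le t,\,Y_t\le x)\\
&=G(t,\La_t)-G(s,\La_s)+\qq[\Theta(\tau,Y_\tau);\,s<\tau\le t].
\end{split}
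\]
Apply the chain rule to $G(r,\La_r)$ on $[s,t']$, let $t'\uparrow t$, and add the jump at $t$. With $\La^c$ the continuous part of $\La$, this gives
\[
G(t,\La_t)-G(s,\La_s)=-\frac12\int_s^tp_{t-r}(x-\La_r)\dd r-\int_s^t\Theta(r,\La_r)\dd\La^c_r-\sum_{s<r\le t}\int_{\La_{r-}}^{\La_r}\Theta(r,y)\dd y.
\]
When $\tau$ is a continuity point of $\La$, we have $Y_\tau=\La_\tau$. This part of the expectation therefore cancels the integral against $\La^c$. Each jump time $r\in(s,t]$ contributes
\[
\qq[\Theta(r,Y_r);\,\tau=r]-\int_{\La_{r-}}^{\La_r}\Theta(r,y)\dd y.
\]
The measure $\qq(\tau=r,\,Y_r\in\cdot)$ has the same mass as Lebesgue measure on $[\La_{r-},\La_r]$, and by \eqref{eq:dom} its distribution function is at least as large. Since $\Theta(r,\cdot)$ is non-increasing, the contribution is non-negative. \qed

\medskip

Suppose that $\La_0=0$ and that $\La$ is continuous on $[0,t]$, and let $F(y)=\qq(X_{0-}\le y)$. Integrating the equality with $s=0$ over $x\le\La_t$ yields
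\begin{equation}\label{eq:fast}
\int_0^\infty\big(y-F(y)\big)\,\Phi\Big(\frac{\La_t-y}{\sqrt t}\Big)\dd y=\frac12\int_0^t\Phi\Big(\frac{\La_t-\La_r}{\sqrt{t-r}}\Big)\dd r\ge\frac t4.
\end{equation}

\subsection{Discrete monitoring of a monotone barrier}

Monitoring a constant barrier at discrete times amounts asymptotically to shifting it by a multiple of $\sqrt\De$, see \cite{BGK}. We need a one-sided version that holds uniformly over monotone barriers.

\begin{lem}\label{lem:mon}
Let $b_0\le b_1\le\cdots$ and $b(r)=b_{\lfloor r/\De\rfloor}$. For $n\ge0$ and $x\in\rr$,
\begin{align}
\pp\big(x+B_{t_m}\ge b_{n-m},\ 0\le m\le n\big)&\le\pp\big(x+\sqrt\De+B_r>b(t_n-r),\ 0\le r\le t_n\big),\label{eq:mon1}\\
\E\sup_{0\le r\le t_n}\big(b(r)-B_r\big)&\le\E\max_{0\le m\le n}\big(b_m-B_{t_m}\big)+\sqrt\De.\label{eq:mon2}
\end{align}
\end{lem}

\noindent\textbf{Proof.} By scaling, let $\De=1$. Call the two sides of \eqref{eq:mon1} $Q_n(x)$ and $q_n(x)$. Then $Q_0=\one_{[b_0,\infty)}\le\one_{(b_0-1,\infty)}=q_0$, and
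\[
Q_{n+1}=\one_{[b_{n+1},\infty)}\,P_1Q_n,\qquad q_{n+1}=\one_{(b_{n+1}-1,\infty)}\,P^{(n)}q_n,
\]
where $P^{(n)}$ is the time-one operator of Brownian motion on $(b_n-1,\infty)$ killed at $b_n-1$. This operator preserves bounded non-negative concave functions. Indeed, with the endpoint translated to $0$, these are mixtures of $1$ and the functions $\min(\cdot,c)$, and their images are concave by the reflection formula. Hence $q_n$ is concave on $(b_n-1,\infty)$ for all $n$.

Assume that $Q_n\le q_n$, and translate so that $b_n=1$. Then $Q_n\le q_n\one_{[1,\infty)}$. By concavity, $q_n(y)\ge yq_n(1)$ on $(0,1)$ and $q_n(y)\le yq_n(1)$ on $[1,\infty)$. For $x\ge b_{n+1}\ge1$, we obtain
\[
\begin{split}
q_{n+1}(x)-Q_{n+1}(x)&\ge\int_0^1\big(p_1(x-y)-p_1(x+y)\big)q_n(y)\dd y-\int_1^\infty p_1(x+y)q_n(y)\dd y\\
&\ge q_n(1)p_1(x)\Big(\int_0^12y\sinh(xy)e^{-y^2/2}\dd y-\int_1^\infty ye^{-xy-y^2/2}\dd y\Big)\\
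&\ge q_n(1)p_1(x)\,e^{-1/2}\big(\tfrac23-e^{-1}\big)\ge0.
\end{split}
\]
This proves \eqref{eq:mon1}. It implies that $\sup_r(b(t_n-r)-B_r)$ is stochastically dominated by $\max_m(b_{n-m}-B_{t_m})+\sqrt\De$. Take expectations and replace $B_r$ by the Brownian motion $B_{t_n-r}-B_{t_n}$. Since $\E B_{t_n}=0$, \eqref{eq:mon2} follows. \qed

\section{Proof of Theorem \ref{thm:loc}}\label{sec:loc}

There is nothing to prove if $\La_0=\alpha$. Otherwise, we discard the mass absorbed at time zero and translate by $\La_0$, which allows us to assume that $\La_0=0$. Extend $g$ by zero, and let $F(y)=\int_0^yg$. We use the representations
\begin{equation}\label{eq:rep}
\La_t=\E F\Big(\sup_{r\le t}(\La_r-B_r)\Big),\qquad \ell_{n+1}=\E F\Big(\max_{m\le n}(\ell_m-B_{t_m})\Big),
\end{equation}
the first of which underlies the contraction argument of \cite{LS}. Choose $\epsilon>0$ such that
\begin{equation}\label{eq:eps}
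\La_{2\epsilon}\le\delta/8\quad\text{and}\quad 2Ae^{-\delta^2/(16\epsilon)}\le\psi(\delta/2),
\end{equation}
and let $M_t=\sup_{r\le t}(\La^\De_r-B_r)$. The first lemma plays the role of \cite[Proposition 2.2]{KRSS}.

\begin{lem}\label{lem:dens}
Let $0<t\le2\epsilon$. Then $P_tg<1$ on $(-\infty,\delta/2]$, and $\E g(M_t+y)\le1-\psi(y)/2$ for $0<y\le\delta/8$.
\end{lem}

\noindent\textbf{Proof.} Recall that $\Phi(-z')\le e^{-(z'^2-z^2)/2}\Phi(-z)$ for $0\le z\le z'$. Since $g\le1-\psi(\delta/2)\one_{[\delta/2,\infty)}+A\one_{(\delta,\infty)}$, we get for $x\le\delta/2$ that
\[
P_tg(x)\le1-\big(\psi(\delta/2)-Ae^{-\delta^2/(8t)}\big)\,\pp(x+B_t\ge\delta/2)<1.
\]
Next, let $\beta=\sup_{r\le t}(-B_r)$. Then $\beta+y\le M_t+y\le\beta+\delta/4$, and therefore
\[
g(M_t+y)\le1-\tfrac12\psi(y)-\tfrac12\psi(\delta/2)\one_{\{\beta\ge\delta/2\}}+A\one_{\{\beta>3\delta/4\}}.
\]
As $\pp(\beta>3\delta/4)\le e^{-\delta^2/(8t)}\pp(\beta\ge\delta/2)$, the second claim follows from \eqref{eq:eps}. \qed

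\medskip

The true front may move much farther than $\sqrt\De$ in one time step. The numerical front cannot.

\begin{lem}\label{lem:speed}
For all small $\De$, we have $\ell_{n+1}-\ell_n\le3\sqrt\De$ whenever $t_n\le2\epsilon$.
\end{lem}

\noindent\textbf{Proof.} Recall that $\ell_1=\ell_0$. For $n\ge1$, let $j<n$ be the largest index with $\ell_{j+1}-\ell_j\le\sqrt\De$. Then
\begin{equation}\label{eq:phase}
\ell_n-\ell_m\ge(t_n-t_m)/\sqrt\De-\sqrt\De,\quad j\le m\le n.
\end{equation}
In particular, $t_n-t_j\le\De+\delta\sqrt\De$. Put $N=\max_{j\le m\le n}(\ell_m-B_{t_m}+B_{t_j})$, which is independent of $Y_{t_j}$. The $\qq$-density of $Y_{t_j}$ is at most $1$ on $(-\infty,\delta/2]$ and at most $A$ everywhere. Hence
\[
\ell_{n+1}-\ell_{j+1}\le\qq(\ell_j\le Y_{t_j}<N)\le\E N-\ell_j+A\,\E(N-\delta/2)^+.
\]
The last term is $o(\sqrt\De)$, uniformly in $n$, because $\ell_n\le\delta/8$ and $t_n-t_j=O(\sqrt\De)$. Add the centred variable $B_{t_n}-B_{t_j}$ to $N$ and use \eqref{eq:phase} to find
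\[
\E N\le\ell_n+\sqrt\De+\E\sup_{r\ge0}\big(B_r-r/\sqrt\De\big)=\ell_n+\tfrac32\sqrt\De.
\]
Thus $\ell_{n+1}-\ell_n\le\ell_{j+1}-\ell_j+\frac32\sqrt\De+o(\sqrt\De)\le3\sqrt\De$. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:loc}.} Let $\De\le\epsilon$ be small, and let $D\le\delta/8$ be the supremum of $\La-\La^\De$ over $[0,\lceil\epsilon/\De\rceil\De]$. Take $t>0$ in this interval and $n=\lceil t/\De\rceil$. By \eqref{eq:rep}, Lemma \ref{lem:dens} and \eqref{eq:mon2},
\[
\La_t\le\La_{t_n}\le\E F(M_{t_n}+D)\le\E F(M_{t_n})+D-\tfrac12\Psi(D)\le\ell_{n+1}+A\sqrt\De+D-\tfrac12\Psi(D).
\]
Lemma \ref{lem:speed} gives $\ell_{n+1}\le\La^\De_t+6\sqrt\De$. Taking the supremum over $t$, we conclude that $\Psi(D)\le2(A+6)\sqrt\De\le14A\sqrt\De$, which is \eqref{eq:loc}.

For the lower bound, set $b=\frac12\Psi^{-1}(\sqrt\De/50)$ and $t=b\sqrt\De/6$. Then $\La^\De_t\le b/2$ by Lemma \ref{lem:speed}. Also, $b/\sqrt t\to\infty$ as $\De\downarrow0$, since $\psi(0+)=0$. By \eqref{eq:nojump} and Lemma \ref{lem:dens}, $\La$ is continuous on $[0,2\epsilon]$. If $\La_t\le b$, then \eqref{eq:fast} gives
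\[
\frac t4\le2b\,\Psi(2b)+\int_{2b}^\infty y\,\Phi\Big(-\frac{y}{2\sqrt t}\Big)\dd y=\frac{12}{50}\,t+o(t),
\]
which is false for small $\De$. Hence $\La_t-\La^\De_t\ge b/2$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{A non-negative heat potential}

The initial law is arbitrary again. Set
\[
Z^\De(t,x)=(x-k_t)^+-\qq(\sigma>t,\,Y_t\le x),\qquad \theta_n=\qq(\sigma=t_{n+1}),\qquad \gamma=\sqrt{8\pi\De},
\]
and define
\begin{equation}\label{eq:H}
H(t,x)=\frac12\int_0^t\big(p_{t-r}(x-\La_r)-p_{t-r}(x-k_r)\big)\dd r+\gamma\sum_{n:\,t_n<t}\theta_n\,p_{t-t_n}(x-k_{t_n}).
\end{equation}
The following proposition is the core of the paper. It serves the same purpose as Kuznetsov's $L^1$ error estimate \cite{Kuz} does for conservation laws.

\begin{prop}\label{prop:H}
We have $H\ge(Z^\De-Z)^+$ on $[0,\infty)\times\rr$.
\end{prop}

\noindent\textbf{Proof.} Both sides vanish at $t=0$. Assume the claim at time $t_n$, and put $a=k_{t_n}=\ell_{n+1}$. Let $t\in(t_n,t_{n+1}]$. By the semigroup property,
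\begin{equation}\label{eq:Hstep}
H(t,x)=P_{t-t_n}H(t_n,\cdot)(x)+\gamma\theta_np_{t-t_n}(x-a)+\frac12\int_{t_n}^t\big(p_{t-r}(x-\La_r)-p_{t-r}(x-a)\big)\dd r.
\end{equation}

\emph{Step 1: evolution before the next absorption.} Let
\[
\widehat Z(t,x):=(x-a)^+-\qq(\sigma>t_n,\,Y_t\le x)=P_{t-t_n}Z^\De(t_n,\cdot)(x)-\frac12\int_{t_n}^tp_{t-r}(x-a)\dd r.
\]
Lemma \ref{lem:duh}, the induction hypothesis and \eqref{eq:Hstep} give
\begin{equation}\label{eq:step1}
H(t,x)\ge\widehat Z(t,x)-Z(t,x)+\gamma\theta_n\,p_{t-t_n}(x-a),\quad x\in\rr.
\end{equation}

\emph{Step 2: $H(t,a)\ge0$.} We have $Z(t,a)=0$, since $a\le\La_t$. A path with $\sigma>t_n$ and $Y_t\le a$ satisfies $Y_{t_{n+1}}<a$, that is $\sigma=t_{n+1}$, with conditional probability at least $\frac12$. Hence $\widehat Z(t,a)\ge-2\theta_n$. Since $\gamma p_{t-t_n}(0)\ge2$, the assertion follows from \eqref{eq:step1}.

\emph{Step 3: $H(t,x)\ge0$ for $x\ne a$.} Let $\nu$ be the law of the Brownian passage time from $x$ to $a$. The strong Markov property gives
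\[
p_s(x-y)\ge\int_0^sp_{s-q}(a-y)\,\nu(\mathrm dq),\quad s>0,\;\;y\in\rr,
\]
with equality for $y=a$. Apply this to each term of \eqref{eq:Hstep}. We have $H(t_n,\cdot)\ge0$, and the only negative term has $y=a$. Therefore
\[
H(t,x)\ge\int_0^{t-t_n}H(t-q,a)\,\nu(\mathrm dq),
\]
which is non-negative by Step 2.

\emph{Step 4: absorption.} For $t<t_{n+1}$ we have $Z^\De=\widehat Z$, so the claim follows from Steps 1--3. Let $t=t_{n+1}$, so that $k_t=a+\theta_n$. All paths absorbed at this time lie below $a$. Hence, for $x\ge k_t$,
\[
Z^\De(t,x)=x-a-\theta_n-\big(\qq(\sigma>t_n,\,Y_t\le x)-\theta_n\big)=\widehat Z(t,x),
\]
and \eqref{eq:step1} applies again. For $x<k_t\le\La_t$, we have $Z^\De(t,x)\le0=Z(t,x)$, so that $H(t,x)\ge0$ suffices. \qed

\medskip

Note that $\int_\rr H(t,x)\dd x\le\gamma\sum_n\theta_n\le\gamma\alpha\le\eta$. For $x\ge\La_t$, \eqref{eq:order} gives $Z^\De(t,x)-Z(t,x)=\qq(\tau\le t<\sigma,\,Y_t>x)$. We record the resulting bound for use in Section \ref{sec:half}:
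\begin{equation}\label{eq:moment}
\qq\big[(Y_t-\La_t)^+;\,\tau\le t<\sigma\big]\le\eta,\quad t\ge0.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\lambda=1/(\alpha+\sqrt T)$. Multiply $H(T,x)\ge0$ by $e^{-\lambda x-\lambda^2T/2}$ and integrate over $\rr$. This gives
\[
\int_0^Te^{-\lambda^2r/2}\big(e^{-\lambda k_r}-e^{-\lambda\La_r}\big)\dd r\le2\gamma\alpha.
\]
Since $\lambda\alpha+\lambda^2T/2\le1$, the integrand is at least $\lambda(\La_r-k_r)/e$. As $2e\sqrt{8\pi}<28$, we obtain
\[
\int_0^T(\La_r-k_r)\dd r\le28\alpha\sqrt\De\,(\alpha+\sqrt T).
\]
Moreover, $\int_0^T(k_r-\La^\De_r)\dd r\le\alpha\min(\De,T)\le\alpha\sqrt{\De T}$. This proves \eqref{eq:L1}.

For \eqref{eq:delay}, put $b=k_{t+h}=\La^\De_{t+h+\De}$ and suppose that $d:=\La_t-b>0$. Integrating $H(t+h,x)\ge0$ over $x\le b$ gives
\[
\int_0^{t+h}\bigg(\Phi\Big(\frac{b-k_r}{\sqrt{t+h-r}}\Big)-\Phi\Big(\frac{b-\La_r}{\sqrt{t+h-r}}\Big)\bigg)\dd r\le2\gamma\alpha.
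\]
The integrand is non-negative. For $r\ge t$, it is at least $\Phi(d/\sqrt h)-\frac12\ge0.34\min(d/\sqrt h,1)$. Hence
\[
\min(d\sqrt h,\,h)\le2\gamma\alpha/0.34<\eta.
\]
For $h\ge\eta$, this forces $d\le\eta/\sqrt h$, which is \eqref{eq:delay}.

The choice $h=\max(\eta,\eta^{2/3})$ gives the bound on $\rho(\De)$. Consequently, $\La^\De_t\to\La_t$ at every continuity point $t>0$, while $\La^\De_0=\La_0$. For monotone functions, convergence on a dense subset of $[0,T]$ containing both endpoints is M1 convergence \cite[Corollary 12.5.1]{Whi}. Finally, $\La^\De$ depends only on $\alpha$ and the initial law. Any two physical solutions thus agree at their common continuity points, and by right-continuity everywhere. \qed

\section{Proof of Theorem \ref{thm:half}}\label{sec:half}

Where the front is fast, the term $\eta/\sqrt h$ in \eqref{eq:delay} can be traded for a delay of order $\eta$. Where it is slow, the density nearby must be small, and a contraction argument takes over. We write $u(s,\cdot)$ for the density of $\qq(\tau>s,\,Y_s\in\cdot)$, and $d_r=\La_r-\La^\De_r$. Given $A\ge1$, we fix $K=K(A)>0$ with $2A^2\Phi(-K)\le1/64$. It suffices to consider small $\De$, and we assume that $\De\le\eta$.

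\subsection{Regions of small density}

\begin{lem}\label{lem:int}
Let $0\le s<t$ and $R:=\sqrt{t-s}\ge2\sqrt\eta$. Suppose that $u(s,\cdot)\le A$ everywhere and that $u(s,\cdot)\le\frac18$ on $(-\infty,\La_t+KR]$. Then $d_t\le40\eta/R+6A\sqrt\De$.
\end{lem}

\noindent\textbf{Proof.} Let $\beta=\sup_{s\le q\le t}(B_s-B_q)$ and $W=\min(A,\frac18+A\one_{\{\beta>KR\}})$, so that $(\E W^2)^{1/2}\le\frac14$. If $N_1\le N_2\le\La_t+\beta$ depend only on the increments of $B$ after time $s$, then
\begin{equation}\label{eq:W}
\qq(\tau>s,\,N_1\le Y_s\le N_2)\le\E[W(N_2-N_1)].
\end{equation}

\emph{Step 1: rough bounds.} For $s\le r'\le r\le t$, take $N_1=\La_{r'}+B_s-B_{r'}$ and $N_2=\La_r+\sup_{r'\le q\le r}(B_s-B_q)$. The event in \eqref{eq:W} then contains $\{r'<\tau\le r\}$. Thus $\La_r-\La_{r'}\le\frac14(\La_r-\La_{r'}+\sqrt{r-r'})$, that is,
\begin{equation}\label{eq:hold}
\La_r-\La_{r'}\le\tfrac13\sqrt{r-r'}.
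\end{equation}
Let $s'=s+2\eta$. Combining \eqref{eq:hold} with \eqref{eq:delay} for $h=\eta$, we get $d_r\le2\sqrt\eta$ on $[s',t]$.

\emph{Step 2: a contraction.} We claim that, for grid times $r'<r$ in $[s',t]$,
\begin{equation}\label{eq:contr}
\La_r-k_r\le\frac{7\eta}{\sqrt{r-r'}}+\frac14\sup_{[r',r]}d+A\sqrt\De.
\end{equation}
The left-hand side is $\qq(\tau\le r',\,\sigma>r)+\qq(r'<\tau\le r<\sigma)$. Apply \eqref{eq:mon1} with the constant barrier $\La^\De_{r'}$, and then the reflection principle. A path at $y$ at time $r'$ escapes absorption by the scheme until $r$ with probability at most $(y-\La^\De_{r'}+\sqrt\De)^+/\sqrt{r-r'}$. By \eqref{eq:moment} and \eqref{eq:order},
\[
\qq(\tau\le r',\,\sigma>r)\le\frac{\eta+d_{r'}(d_{r'}+\sqrt\De)}{\sqrt{r-r'}}\le\frac{7\eta}{\sqrt{r-r'}}.
\]
For the second term, define
\[
N_1=\max_{r'\le t_m\le r}(\ell_m+B_s-B_{t_m}),\quad N=\sup_{r'\le q\le r}(\La^\De_q+B_s-B_q),\quad N_2=\sup_{r'\le q\le r}(\La_q+B_s-B_q).
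\]
On $\{r'<\tau\le r<\sigma\}$ we have $N_1\le Y_s\le N_2$. Furthermore, $0\le N_2-N\le\sup_{[r',r]}d$, while $N\ge N_1$ and $\E(N-N_1)\le\sqrt\De$ by \eqref{eq:mon2}. Now \eqref{eq:W} gives \eqref{eq:contr}.

\emph{Step 3: conclusion.} Let $S=\sup_{s'\le q\le t}\sqrt{q-s'}\,d_q$. Take $q\in[s',t]$ and put $w=q-s'$. If $w<6\De$, then $\sqrt w\,d_q\le5\eta$. Otherwise, let $r=(\lfloor q/\De\rfloor-1)\De$, and let $r'$ be the first grid time not less than $s'+w/4$. Then $r-r'\ge w/4$ and $k_r=\La^\De_q$, and $\La_q-\La_r\le\sqrt\De$ by \eqref{eq:hold}. From \eqref{eq:contr},
\[
\sqrt w\,d_q\le14\eta+\tfrac12S+(A+1)R\sqrt\De.
\]
Hence $S\le28\eta+4AR\sqrt\De$. Since $t-s'\ge R^2/2$, we have $d_t\le\sqrt2S/R$, and the lemma follows. \qed

\subsection{Slow fronts have small density}

For $0<h\le t$, write $v=(\La_t-\La_{t-h})/h$ for the average speed of the front.

\begin{lem}\label{lem:hopf}
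There is a $c_K>0$, depending only on $K$, with the following property. If $2h\le R^2\le t$ and $u(t-R^2,\cdot)$ exists, then $c_K\,u(t-R^2,x')\le vR$ for some $x'$ with $(K+1)R\le x'-\La_{t-h}\le(K+2)R$.
\end{lem}

\noindent\textbf{Proof.} Consider a path that is alive at time $t-R^2$, at such a point $x'$. If its next visit to the level $\La_{t-h}$ occurs during $(t-h,t]$, then $\tau\in(t-h,t]$. By the formula for the Brownian passage time density, this has probability at least $c_Kh/R^2$. Hence $vh\ge c_KhR^{-2}\int u(t-R^2,x')\dd x'$, where the integral runs over an interval of length $R$. \qed

\begin{prop}\label{prop:dich}
Let $\kappa\ge1$ and $0<R_0\le\sqrt t$. Suppose that, for all $R\in(0,R_0]$ and $s=t-R^2$, we have $u(s,\cdot)\le A$ and
\begin{equation}\label{eq:quasi}
u(s,x)\le\kappa\,u(s,x')+\tfrac1{16},\quad x\le x'\le\La_t+(K+2)R.
\end{equation}
Put $c_*=\min(c_K/(16\kappa),1)$ and $h=40\eta/c_*$. If $4h\le R_0^2$, then
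\[
\La_{t-h}\le\La^\De_{t+h+\De}+6A\sqrt\De+\frac{40\eta}{R_0}\,\one_{\{vR_0<c_*\}}.
\]
\end{prop}

\noindent\textbf{Proof.} If $v\sqrt h\ge c_*/2$, then $\La_t-\La_{t-h}=vh\ge\eta/\sqrt h$, and \eqref{eq:delay} gives the claim. Otherwise, let $R=\min(c_*/v,R_0)$. Then $R\ge2\sqrt h$ and $vh\le R$. The point $x'$ of Lemma \ref{lem:hopf} therefore lies in $[\La_t+KR,\La_t+(K+2)R]$, and $\kappa u(s,x')\le\frac1{16}$. By \eqref{eq:quasi}, Lemma \ref{lem:int} applies, so that
\[
\La_{t-h}+vh=\La_t\le\La^\De_t+40\eta/R+6A\sqrt\De.
\]
If $vR_0\ge c_*$, then $40\eta/R=vh$. If not, then $R=R_0$. \qed

\subsection{Proof of Theorem \ref{thm:half}}

It remains to check \eqref{eq:quasi}. One-sided derivative bounds of a similar nature appear in \cite{Mun}.

\medskip

\noindent\textbf{(a).} Let $\pi_s(y,x)$ be the probability that a Brownian bridge from $y$ to $x$ stays above $\La$ on $[0,s]$. It is non-decreasing in $x$, and $u(s,x)=\alpha\E[p_s(x-X_{0-})\pi_s(X_{0-},x)]$. Since $X_{0-}\ge0$, the function
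\[
x\mapsto e^{x^2/(2s)}u(s,x)=\frac{\alpha}{\sqrt{2\pi s}}\,\E\Big[e^{xX_{0-}/s-X_{0-}^2/(2s)}\,\pi_s(X_{0-},x)\Big]
\]
is non-decreasing, and it vanishes for $x\le0$. Thus Proposition \ref{prop:dich} applies to all $t\ge T_0$, for small $\De$, with
\[
R_0=\sqrt{T_0/2},\qquad A=\max\big(1,\alpha/\sqrt{\pi T_0}\big),\qquad \kappa=\exp\big((\alpha+(K+2)R_0)^2/T_0\big).
\]
Using it with $t+h$ in place of $t$ gives (a).

\medskip

\noindent\textbf{(b).} In view of (a), we only need to treat a neighbourhood of $t=0$. If $\limsup_{x\downarrow0}g(x)<1$, we use Theorem \ref{thm:loc} with a constant $\psi$. Otherwise, let $g\le A$ everywhere and $g\ge c>0$ on $(0,\delta)$. Choose $T_1>0$ such that
\[
\La_{T_1}-\La_0+(K+2)\sqrt{T_1}\le\delta/2\quad\text{and}\quad A\,\pp(B_{T_1}\ge\delta/2)\le1/16.
\]
By time reversal, $u(s,x)=\E[g(x+B_s-\La_0)\one_{E_x}]$, where the event $E_x=\{x+B_r>\La_{s-r},\ 0\le r\le s\}$ increases with $x$. For $0\le s\le T_1$ and $x\le x'\le\La_0+\delta/2$, it follows that
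\[
u(s,x)\le A\,\pp(E_{x'})\le\frac Ac\,u(s,x')+\frac1{16}.
\]
So Proposition \ref{prop:dich} applies to all $t\in[4h,T_1]$, with $\kappa=A/c$ and $R_0=\sqrt t$. Lemma \ref{lem:hopf} with $R=\sqrt t$ gives $vR_0\ge c_Kc\ge c_*$, so the indicator vanishes. Taking $t=r+4h$, we conclude that $\La_r\le\La^\De_{r+5h+\De}+6A\sqrt\De$ for $0\le r\le T_1/2$ and small $\De$. \qed

\section{Sharpness of the rates}\label{sec:sharp}

\subsection{Proof of Proposition \ref{prop:sharp}(a)}

We count paths that touch the front between two grid times and then escape. Below, $c>0$ is independent of $\De$ and may change from line to line.

Since $\La_0<\alpha$ and $\La$ is right-continuous, there is an $s\in(0,T_0/4]$ with $\qq(\tau>s,\,Y_s\in[\alpha+1,\alpha+2])>0$. Comparison with Brownian motion killed at the constant level $\La_r$ gives
\begin{equation}\label{eq:lin}
u(r,\La_r+y)\ge cy,\quad r\in[T_0/2,T_0],\;\;0<y\le1.
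\end{equation}
Let $V=16\alpha/T_0$. Call $t_n\in[T_0/2,3T_0/4]$ \emph{good} if $\La_{t_m}-\La_{t_n}\le V(t_m-t_n)$ for all $m>n$. Proceeding from left to right, we can cover the other grid times in this range by disjoint intervals $[t_n,t_m)$ with $\La_{t_m}-\La_{t_n}>V(t_m-t_n)$. Their total length is at most $T_0/16$. Hence there are at least $T_0/(8\De)$ good times when $\De$ is small.

For a good $t_n$, consider the intersection of the following events:
\begin{enumerate}[(i)]
\item $\tau>t_n$ and $Y_{t_n}-\La_{t_n}\in[\sqrt\De,2\sqrt\De]$;
\item $Y$ visits $\La_{t_n}$ during $(t_n,t_{n+1})$, and $Y_{t_{n+1}}\ge\La_{t_n}+2\sqrt\De$;
\item $Y_r>\La_{t_n}+V(r-t_n)$ for all $r\in[t_{n+1},T]$.
\end{enumerate}
By \eqref{eq:lin}, the first has $\qq$-measure at least $c\De$. The successive conditional probabilities of the other two are at least $c$ and $c\sqrt\De$. On the intersection, $\tau\in(t_n,t_{n+1})$ and $\sigma>T$, so these events are disjoint for different $n$. Summing over good times gives $\qq(\tau\le T_0,\,\sigma>T)\ge c\sqrt\De$, and the first claim follows from \eqref{eq:order}. The second follows because $\int_0^T(\La_t-\La^\De_t)\dd t\le(\alpha+T)\rho(\De)$. \qed

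\subsection{Proof of Proposition \ref{prop:sharp}(b)}

The density consists of plateaus at the critical height, separated by gaps. The true front crosses a plateau almost at once, while the scheme needs a time of order $\sqrt\De$, during which some mass escapes into the next gap.

Let $x_j=2^{-j}\alpha$ for $j\ge1$, and let $\beta_1=\alpha/4$. We choose $\De_1,\beta_2,\De_2,\beta_3,\ldots$ in this order, with $0<\beta_{j+1}\le\beta_j/2$ and $\De_j\downarrow0$. Let $X_{0-}$ have the density $g/\alpha$, where $g$ is the indicator function of
\[
\Big(0,\alpha+\sum_j\beta_j\Big)\setminus\bigcup_j(x_j,x_j+\beta_j).
\]
Then $\La_0=0$, and $\La$ is continuous by \eqref{eq:nojump}. If $\ell_m\le m\sqrt\De$ for all $m\le n$, then \eqref{eq:rep} and $g\le1$ give $\ell_{n+1}\le\E\max_{m\le n}(m\sqrt\De-B_{t_m})\le(n+\frac12)\sqrt\De$. Hence $\La^\De_t\le t/\sqrt\De$ for all $t$.

Suppose that $\beta_1,\ldots,\beta_j$ have been chosen. Write $x=x_j$, $\beta=\beta_j$, $r_0=x\sqrt\De/2$ and $w=c_1r_0^{2/3}$, with an absolute constant $c_1>0$ fixed below. All the estimates that follow are uniform in the later choices.

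\medskip

\emph{Choice of $\De_j$.} Let $\zeta=\E(\sup_{r\le2w}B_r-\beta/2)^+$, which is $o(\De)$ as $\De\downarrow0$. As long as $t\le2w$ and $\La_t\le x+\beta/2$, the absorbed mass that started to the right of $x$ is at most $\zeta$, so that $\La_t\le x+\zeta$. By continuity, this remains true up to time $2w$ when $\De$ is small. In view of \eqref{eq:order},
\[
\La^\De_{2w}\le x+\zeta-\qq(Y_0\le x,\,\sigma>2w).
\]
The numerical front is at most $x/2$ on $[0,r_0]$ and at most $x+\sqrt{r_0}$ on $[0,2w]$. Consider the paths that start in $[x-\sqrt{r_0},x]$, stay above $x-2\sqrt{r_0}$ on $[0,r_0]$, exceed $x+2\sqrt{r_0}$ at time $r_0$, and stay above $x+\sqrt{r_0}$ on $[r_0,2w]$. For small $\De$, we have $r_0\le w$, these paths satisfy $\sigma>2w$, and their mass is at least $c_0\sqrt{r_0}\sqrt{r_0/w}$ with an absolute constant $c_0>0$. With $c_1=(c_0/4)^{2/3}$, this bound equals $4w$. We can thus fix $\De=\De_j$ so small that
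\[
\La^\De_{2w}\le x-3w\quad\text{and}\quad w=c_1(x/2)^{2/3}\De^{1/3}\ge\omega(\De)\De^{1/3}.
\]

\emph{Choice of $\beta_{j+1}$.} We have $0\le y-F(y)\le2\beta_{j+1}+(y-x)^+$ for $y\ge0$. If $\La_w\le x-w$, then \eqref{eq:fast} gives
\[
\frac w4\le2\beta_{j+1}\int_0^\infty\Phi\Big(\frac{x-y}{\sqrt w}\Big)\dd y+\int_0^\infty y\,\Phi\Big(-\frac{w+y}{\sqrt w}\Big)\dd y.
\]
The last integral is strictly less than $\int_0^\infty y\,\Phi(-y/\sqrt w)\dd y=w/4$. Hence $\La_w>x-w$ once $\beta_{j+1}$ is small enough.

With these choices, $\La_w>\La^{\De_j}_{2w}+w$, and therefore $\rho(\De_j)\ge w\ge\omega(\De_j)\De_j^{1/3}$. \qed

\end{document}
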